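\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}
\swapnumbers

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\cO{\mathcal O}
\def\hO{\widehat{\mathcal O}}
\def\cN{\mathcal N}
\def\m{\mathfrak m}
\def\Jet{\operatorname{Jet}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Failure of Artin approximation for integrable differential forms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a formal foliation of codimension $q$ in $n$ variables need not be approximable by convergent ones, whenever $1\le q\le n-2$. In three variables we give an explicit integrable one-form whose $6$-jet belongs to no convergent integrable form. We also prove that a jet of fixed order may force arbitrarily fast divergence, that convergent foliations need not be approximable by algebraic ones, and that strong approximation fails for the Frobenius equations.
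\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Let $\omega$ be an integrable $q$-form whose coefficients are formal power series in $n$ variables. It defines a formal foliation of codimension $q$, and for $q=1$ integrability means $\omega\wedge d\omega=0$. The truncations of $\omega$ are in general not integrable. Our problem is whether, for each $k$, some \emph{convergent} integrable form has the same $k$-jet as $\omega$.

For polynomial equations without derivatives there are three theorems of M.~Artin \cite{A1}, \cite{A2}, surveyed in \cite{Ro}. Formal solutions are approximated to any order by convergent solutions. They are even approximated by algebraic solutions. And an approximate solution of high enough order has the same $k$-jet as an exact one (strong approximation). These theorems fail for general differential equations, see \cite{DL}, \cite{Ro}. This does not decide our problem, in which the unknown is the foliation itself. For instance, Euler's equation has a divergent solution, and yet all three statements are trivially true for $q=n-1$, where every form is integrable.

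The classical results on integrable forms point towards a positive answer. The theorems of Malgrange \cite{M1} and Mattei--Moussu \cite{MM} pass from formal to convergent first integrals. Camacho--Lins Neto \cite{CL} and Cerveau--Mattei \cite{CM} obtain normal forms under genericity hypotheses on the initial part, and a form such as $g\,df$, or a logarithmic form, is approximated by truncating the functions that define it. In the other direction, Genzmer--Teyssier \cite{GT} and Ram\'irez \cite{Ra} found non-algebraizable germs. These live in the plane, so no finite jet detects them. To our knowledge the three approximation problems have remained open.

Here we answer all three negatively, for every $1\le q\le n-2$. The precise statement is Theorem \ref{main}. The simplest instance is the following. Put
$$f=x^2+z^3,\qquad p(z)=\sum_{k\ge0}\frac{(1/2)_k\,(3/2)_k}{k!}\,z^k .$$
Then the formal one-form
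\begin{equation}\label{explicit}
\begin{split}
\omega={}&f^2\,\bigl(z\,dy-y\,dz-p\,(z\,dx-x\,dz)\bigr)\\
&-\bigl(yz^2+xz^2(z^2p'-p)-\tfrac12x^3p\bigr)\,(z\,df-2f\,dz)
\end{split}
\end{equation}
is integrable, and every integrable form with the same $6$-jet diverges. We also show that approximation is not restored if convergence is replaced by a Gevrey condition, or by any other bound on the coefficients. This contrasts with Maillet's theorem for ordinary differential equations \cite{M2}.

The mechanism is as follows. For a dicritical form, a finite jet determines exactly the foliation induced on the exceptional divisor of the blow-up (Section \ref{down}), a fact exploited in \cite{CL}, \cite{CM}. If the leaves have a simple tangency with this divisor, every integrable extension of the jet gives an involution of the induced foliation (Section \ref{folds}). In dimension two, tangency involutions are well-known invariants of dicritical singularities \cite{Ca}, \cite{ORV}. In higher dimension they must in addition be symmetries of a prescribed differential equation. We construct jets for which this symmetry is obstructed by a divergent series (Section \ref{linear}) or by resonances (Section \ref{small}). Section \ref{end} contains the main Theorem and the end of its proof.

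\section{Notation.}

The following notation is in force throughout.

\begin{flushleft}
$\hO$ = ring of formal power series over $\C$ in $n$ variables, with maximal ideal $\m$.

\medskip
$\cO\subset\hO$ = convergent series.

\medskip
$\cN\subset\hO$ = series that are algebraic over the polynomial ring. Recall that $\cN\subset\cO$.

\medskip
$\cO(M)$, for a sequence $M=(M_j)$ of positive numbers, = series $\sum c_\beta x^\beta$ such that, for some positive integer $L$,
\begin{equation}\label{bound}
|c_\beta|\le L^{|\beta|+1}M_{|\beta|}\quad\text{for all }\beta .
\end{equation}

$j^k\omega$ = the $k$-jet of a form $\omega$, that is, its coefficients modulo $\m^{k+1}$.

All congruences between forms are understood coefficient by coefficient.

\medskip
$(a)_k=a(a+1)\cdots(a+k-1)$, and $(a)_0=1$.

\medskip
$(x,y_1,\dots,y_q,z)$ = coordinates of $\C^{q+2}$, and $y=y_1$.

\medskip
$\pi$ = the blow-up chart $x=st$, $y_i=sv_i$, $z=s$. We write $v=v_1$.

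\medskip
$K=\C(v_1,\dots,v_q)$ and $K_0=\C(v_2,\dots,v_q)$.

\medskip
$u=s+t^2$ and $D=\partial_t-2t\,\partial_s$. Thus $Du=0$, $D$ commutes with $\partial_s$, and
$$dh=(Dh)\,dt+(\partial_sh)\,du+(\partial_vh)\,dv\quad\text{for } h=h(t,v,s).$$
\end{flushleft}

\begin{definition}
A $q$-form $\omega$ is \emph{integrable} if
\begin{equation}\label{frob}
(i_\Xi\,\omega)\wedge\omega=0,\qquad (i_\Xi\,\omega)\wedge d\omega=0
\end{equation}
for every constant $(q-1)$-vector $\Xi$. For $\mathcal R\subset\hO$ we denote by $\Jet^k(\mathcal R)$ the set of $k$-jets of integrable $q$-forms with coefficients in $\mathcal R$.
\end{definition}

For $\omega\ne0$, the equations \eqref{frob} say that, over the field of fractions, the kernel of $\omega$ has codimension $q$ and is closed under brackets (see \cite{Me}). They are preserved by pull-back and by multiplication by functions.

\section{Blowing down one-forms.}\label{down}

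\begin{definition}
A one-form $\Omega=A\,dt+B\,dv+C\,ds$ with $A,B,C\in\C[t,v][[s]]$ is \emph{of type} $N\ge2$ if, for all $k$, the coefficients of $s^k$ in $A,B,C$ have total degree at most $k+N-2$ in $(t,v)$. We then write
$$\nu=N+2q-2,\qquad \Omega^{(q)}=\Omega\wedge dv_2\wedge\dots\wedge dv_q .$$
\end{definition}

\begin{proposition}\label{blowdown}
Let $\Omega$ be of type $N$. There is a unique formal $q$-form $\omega$ on $\C^{q+2}$ with $\pi^*\omega=s^\nu\,\Omega^{(q)}$. Moreover:

a) If $\Omega\wedge d\Omega\equiv0 \bmod s^l$, then $\omega$ satisfies \eqref{frob} modulo $\m^l$. In particular, $\omega$ is integrable if $\Omega$ is.

b) $j^\nu\omega$ depends only on $\Omega \bmod s^2$, and does so linearly.

c) If $j^\nu\omega'=j^\nu\omega$, then $s^{-\nu}\pi^*\omega'$ has no poles and is congruent to $\Omega^{(q)}$ modulo $s$.
\end{proposition}

\begin{proof}
Put $\theta_i=z\,dy_i-y_i\,dz$. We have
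$$s^2dt=\pi^*(z\,dx-x\,dz),\qquad s^2dv_i=\pi^*\theta_i,\qquad s^2ds=\pi^*(z^2dz).$$
For $a+b\le k+N-2$, the monomial $s^{k+N-2}t^av^b$ is the pull-back of a monomial of degree $k+N-2$. Hence $s^N\Omega=\pi^*\omega_1$ for a formal one-form $\omega_1$ in $x,y,z$, and we take $\omega=\omega_1\wedge\theta_2\wedge\dots\wedge\theta_q$. Uniqueness holds because $\pi^*$ is injective.

a) The form $i_\Xi\,\omega$ is an $\hO$-linear combination of $\omega_1$ and the $\theta_i$, so the first equation of \eqref{frob} holds. From $\theta_i\wedge d\theta_i=0$ we get $\theta_i\wedge d\omega=0$. Also
$$\omega_1\wedge d\omega=\omega_1\wedge d\omega_1\wedge\theta_2\wedge\dots\wedge\theta_q .$$
Now $\pi^*(\omega_1\wedge d\omega_1)=s^{2N}\Omega\wedge d\Omega$ and $\pi^*(dx\wedge dy\wedge dz)=s^2dt\wedge dv\wedge ds$. A series lies in $\m^j$ if and only if its pull-back is divisible by $s^j$. Therefore $\omega_1\wedge d\omega_1\equiv0 \bmod \m^{2N-2+l}$.

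b) The terms of $\Omega$ containing $s^k$ contribute to $\omega$ in degrees at least $\nu-1+k$.

c) The form $\pi^*(\omega'-\omega)$ is divisible by $s^{\nu+1}$.
\end{proof}

We call $\omega$ the \emph{blow-down} of $\Omega$. When $n>q+2$ we regard it as a form on $\C^n$, by pull-back under the projection to $\C^{q+2}$.

\section{Folds and reflections.}\label{folds}

In this section a bar denotes the substitution $s=0$.

\begin{definition}
The form $\Omega=A\,dt+B\,dv+C\,ds$ has a \emph{fold} if, in the ring $K[[t]]$, the series $\bar C$ is a unit and $\bar A$ has order exactly one. A \emph{trace} of $\Omega$ is a derivation $\delta$ of $K((t))$ which is a non-zero $K((t))$-multiple of $\bar B\,\partial_t-\bar A\,\partial_v$.
\end{definition}

Thus $\delta$ defines the foliation induced on the exceptional divisor.

\begin{definition}
A \emph{reflection} of $\delta$ is an involutive $\C$-automorphism $\iota$ of $K[[t]]$, extended to $K((t))$, such that
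$$\iota(v)=v,\qquad \iota(t)\equiv-t \bmod t^2,\qquad \iota(h)\equiv h \bmod t\ \text{ for } h\in K,$$
and $\iota\delta\iota=\rho\,\delta$ for some $\rho\in K((t))$. It is \emph{convergent} if $\iota(t)$ is the expansion of a function holomorphic near $(0,v^0)$, for some $v^0\in\C^q$.
\end{definition}

We shall use the relation $\iota\delta\iota=\rho\,\delta$ in the form
\begin{equation}\label{commute}
\delta(\iota h)=\iota(\rho\,\delta h),\qquad h\in K((t)).
\end{equation}

\begin{proposition}\label{key}
Let $\Omega$ be of type $N$, not necessarily integrable, with a fold, trace $\delta$ and blow-down $\omega$.

a) If $j^\nu\omega\in\Jet^\nu(\hO)$, then $\delta$ has a reflection.

b) If $j^\nu\omega\in\Jet^\nu(\cO)$, then $\delta$ has a convergent reflection.
\end{proposition}

\begin{proof}
a) Let $\omega'$ be integrable with $j^\nu\omega'=j^\nu\omega$. After restricting to $\C^{q+2}$ we may suppose $n=q+2$. The form $\Pi=s^{-\nu}\pi^*\omega'$ is integrable and congruent to $\Omega^{(q)}$ modulo $s$, by Proposition \ref{blowdown} c). In particular the coefficient of $ds\wedge dv_2\wedge\dots\wedge dv_q$ in $\Pi$ is a unit of $K[[t,s]]$. So the kernel of $\Pi$ has a basis
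$$X=\partial_t+a\,\partial_s+\sum_{i\ge2}a_i\,\partial_{v_i},\qquad
Y=\partial_v+b\,\partial_s+\sum_{i\ge2}b_i\,\partial_{v_i}$$
with coefficients in $K[[t,s]]$, where $\bar a=-\bar A/\bar C$ and $\bar a_i=0$. The bracket $[X,Y]$ lies in the kernel and annihilates $t$ and $v$. Hence it is zero, and $Y$ preserves the ring
$$\mathcal I=\{h\in K[[t,s]] : Xh=0\}.$$

Solving $Xh=0$ in powers of $t$, we see that each $h_0\in K[[s]]$ is the value at $t=0$ of a unique $h\in\mathcal I$. Let $H$ and $W_i$ be the solutions with initial values $s$ and $v_i$; note that $W_1=v$. Then $\mathcal I=\C(W_1,\dots,W_q)[[H]]$. The field $K'=\C(\bar W_1,\dots,\bar W_q)\subset K[[t]]$ maps isomorphically onto $K$ modulo $t$, and $\bar{\mathcal I}=K'[[\bar H]]$.

Setting $s=0$ in $XH=0$ gives
$$\partial_t\bar H=(\bar A/\bar C)\ \overline{\partial_sH}.$$
At $t=0$ we have $\bar H=0$ and $\overline{\partial_sH}=1$. Thus $\bar H$ has order exactly two, and we may write
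$$\bar H=\gamma\,\tau^2,\qquad \gamma\in K'-\{0\},\qquad \tau\equiv t \bmod t^2 .$$
Then $K[[t]]=K'[[\tau]]$. Define $\iota$ as the identity on $K'$ and by $\iota(\tau)=-\tau$. This involution fixes $v$, satisfies the two required congruences, and is the identity on $\bar{\mathcal I}$.

The vector field $\delta$ belongs to the kernel of $\Pi \bmod s$, so $\delta=\delta(t)\bar X+\delta(v)\bar Y$. Here $\delta(v)\ne0$ because $\bar A\neq0$. Put $\delta_1=\delta/\delta(v)$. For $h\in\mathcal I$ we obtain $\delta_1\bar h=\overline{Yh}\in\bar{\mathcal I}$. Therefore the derivations $\iota\delta_1\iota$ and $\delta_1$ agree on $K'((\bar H))$, and hence on its quadratic extension $K((t))$. So $\iota$ is a reflection.

b) Suppose $\omega'$ converges. Choose $v^0$ so that $\bar C$ and $\partial_t\bar A$ do not vanish at $(0,v^0)$. Near the point $(0,v^0,0)$ the field $X$ is holomorphic, and so are $H$ and the $W_i$. The element $\gamma$ is the value at $t=0$ of $\partial_t\bar A/2\bar C$, a rational function of $v$ which is regular and non-zero at $v^0$. Hence $(\tau,\bar W_1,\dots,\bar W_q)$ are holomorphic coordinates near $(0,v^0)$, and $\iota$ is the change of sign of the first one.
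\end{proof}

\section{A family of Euler equations.}\label{linear}

For $(\kappa,c)\in\C^2$ let
$$g(t)=ct+\frac{\kappa t^3}{1-\kappa t^2}=\sum_{k\ge0}g_k\,t^{2k+1},$$
and let $\varphi=\sum_{k\ge0}\varphi_k\,t^{2k+1}$ be the formal solution of
\begin{equation}\label{euler}
\varphi-\tfrac12\,t^3\varphi'=g .
\end{equation}
We also introduce the entire function $\Phi(\kappa)=\sum_{j\ge1}\kappa^j/(1/2)_j$.

\begin{lemma}\label{conv}
The series $\varphi$ converges if and only if $c=-\Phi(\kappa)$.
\end{lemma}

\begin{proof}
Equation \eqref{euler} reads $\varphi_0=c$ and $\varphi_k=(k-\frac12)\varphi_{k-1}+\kappa^k$ for $k\ge1$. Hence
$$\varphi_k=(1/2)_k\Bigl(c+\sum_{j=1}^k\kappa^j/(1/2)_j\Bigr).$$
If $c+\Phi(\kappa)\ne0$, this grows factorially. Otherwise $\varphi_k=-\sum_{j>k}\kappa^j/(k+\frac12)_{j-k}$, so that $|\varphi_k|\le|\kappa|^k\,\Phi(|\kappa|)$.
\end{proof}

We extend \eqref{euler} off the divisor $s=0$ by means of Abel's integral equation.

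\begin{definition}
Put
$$p(s)=\sum_{k\ge0}\frac{(3/2)_k}{k!}\,\varphi_k\,s^k,\qquad
\psi=\int_0^tp(u-r^2)\,dr\ \in\ \C[[t,u]]=\C[[t,s]],$$
$$\Omega_{\kappa,c}=(1-\kappa u)\,\bigl(u^2\,d(v-\psi)-(v-\psi)\,du\bigr).$$
\end{definition}

The series $\psi$ is odd in $t$. Since $\int_0^1(1-r^2)^kdr=k!/(3/2)_k$, it satisfies
\begin{equation}\label{abel}
D\psi=p(s),\qquad \psi|_{s=0}=\varphi .
\end{equation}

\begin{proposition}\label{linfamily}
a) $\Omega_{\kappa,c}$ is integrable and of type $8$. It is of type $6$ if $\kappa=0$.

b) It has a fold, with trace $\delta=\frac12t^3\partial_t+(v-g)\,\partial_v$.

c) The Taylor coefficients of its blow-down are polynomials in $\kappa,c$ over $\Q$. The blow-down converges if $\varphi$ does.
\end{proposition}

\begin{proof}
a) The form is the pull-back of a form in two variables under $(u,v-\psi)$, so it is integrable. By \eqref{abel},
\begin{equation}\label{expanded}
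\Omega_{\kappa,c}=(1-\kappa u)\,u^2\,(dv-p(s)\,dt)-\bigl((1-\kappa u)\,v+R\bigr)\,du,
\end{equation}
where $R=(1-\kappa u)(u^2\partial_s\psi-\psi)$. Write $R=\sum_{j\ge0}R_j(s)\,t^{2j+1}$. Let $e=2$ if $\kappa=0$, and $e=3$ otherwise. We claim that $R_j=0$ for $j\ge e$.

First,
\begin{equation}\label{DR}
DR=(1-\kappa u)\,\bigl(u^2p'(s)-p(s)\bigr)
\end{equation}
has degree at most $2e$ in $t$. Taking the coefficient of $t^{2j}$ we find $(2j+1)R_j=2R_{j-1}'$ for $j>e$. So $R_{e+i}$ is a non-zero constant times the $i$-th derivative of $R_e$.

Second, \eqref{abel} gives $\varphi'=c+2t\,\partial_s\psi$ on $s=0$. Together with \eqref{euler} this yields
$$R|_{s=0}=-(1-\kappa t^2)\,\bigl(g+\tfrac12ct^3\bigr),$$
a polynomial of degree at most $2e-1$. So $R_j(0)=0$ for $j\ge e$. It follows that $R_e$ and all its derivatives vanish at $0$, which proves the claim.

The coefficients of $dt,dv,ds$ in \eqref{expanded} are therefore polynomials in $(t,v)$ over $\C[[s]]$, of degree at most $2e$. Thus the form is of type $2e+2$.

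b) From \eqref{expanded}, $\bar C=-v+O(t)$ and $\bar A=-2tv+O(t^2)$. The restriction of the form to $s=0$ is a multiple of $t^3d(v-\varphi)-2(v-\varphi)\,dt$. It annihilates $\delta$, because $\delta(v-\varphi)=v-\varphi$ by \eqref{euler}.

c) The first assertion is clear from the construction. Since $(3/2)_k/k!\le k+1$, convergence of $\varphi$ implies that of $p$, $\psi$ and the $R_j$. The coefficients of the blow-down are then polynomials in $x$ and the $y_i$ over $\C\{z\}$.
\end{proof}

\begin{remark}\label{example}
Let $(\kappa,c)=(0,1)$. Then $\varphi_k=(1/2)_k$. From \eqref{DR} we get $R_0=s^2p'-p$ and $-2R_1'=p'$. As $R_1(0)=-\frac12$, we have $R_1=-p/2$. Substitute $u=f/z^2$ in \eqref{expanded} and multiply by $z^6$. The result is \eqref{explicit}, which is thus the blow-down of $\Omega_{0,1}$ for $q=1$.
\end{remark}

\begin{proposition}\label{stokes}
If $\delta=\frac12t^3\partial_t+(v-g)\,\partial_v$ has a convergent reflection, then $\varphi$ converges.
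\end{proposition}

\begin{proof}
Put $w=v-\varphi$. Then $K((t))=K_0(w)((t))$, and in these coordinates $\delta=\frac12t^3\partial_t+w\,\partial_w$.

We begin by showing that $\ker\delta=K_0$. Let $h=\sum_{j\ge m}h_j(w)\,t^j$ satisfy $\delta h=0$, with $h_m\ne0$. Then $h_m'=0$ and $w\,h_{m+2}'=-mh_m/2$. The derivative of a rational function has no residues, so $m=0$ and $h_0\in K_0$. The element $h-h_0$ of $\ker\delta$ lies in $tK[[t]]$, so by the same argument it is zero.

Let $\iota$ be a convergent reflection and $\sigma=\iota(t)$. Set
$$\Delta=\frac1{t^2}-\frac1{\sigma^2},\qquad Z=\log\frac{\iota w}{w}\ \in\ tK[[t]].$$
We have $\delta(-1/t^2)=1$ and $\delta w=w$. By \eqref{commute}, both $\delta\Delta$ and $\delta Z$ equal $\iota\rho-1$. Hence $\Delta-Z\in K_0$. But $\iota$ changes the sign of $\Delta-Z$, and $\iota$ is the identity modulo $t$. Therefore $\Delta=Z$. In particular $\Delta$ is holomorphic near $(0,v^0)$, it vanishes on $t=0$, and
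\begin{equation}\label{first}
v-\varphi(\sigma)=e^{\Delta}\,(v-\varphi(t)).
\end{equation}

We now compute $\varphi(\sigma)$ in a second way. Let $\chi(t,T)=t\,(1-Tt^2)^{-1/2}$. By the definition of $\Delta$ we have $\sigma=-\chi(t,\Delta)$. Since $\partial_T\chi=\chi^3/2$, equation \eqref{euler} gives $\partial_T\bigl(e^{-T}\varphi(\chi)\bigr)=-e^{-T}g(\chi)$. Hence, in $\C[[t,T]]$,
$$\varphi(\chi(t,T))=e^T\bigl(\varphi(t)-r(t,T)\bigr),\qquad r(t,T)=\int_0^Te^{-S}g(\chi(t,S))\,dS,$$
and $r$ is convergent. As $\varphi$ is odd, $\varphi(\sigma)=-e^\Delta\bigl(\varphi(t)-r(t,\Delta)\bigr)$. Substituting this in \eqref{first} we arrive at
$$2\,\varphi(t)=(1-e^{-\Delta})\,v+r(t,\Delta).$$
The right-hand side is holomorphic near $(0,v^0)$, so $\varphi$ converges.
\end{proof}

\section{A family with small divisors.}\label{small}

Fix a transcendental number $\varepsilon$. For $\mu$ in the interval $\Lambda=[-5,-4]$ define
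$$f_\mu=(\mu+t)\,v-(\mu+2+t)\,t^2v^2+\varepsilon\,t^4v^3,\qquad \delta_\mu=t\,\partial_t+f_\mu\,\partial_v .$$
Let $\Lambda_0\subset\Lambda$ be the dense subset of fractions $-J/I$ in lowest terms with $J$ odd and $I\ge2$.

\begin{proposition}\label{nonlin}
Let $\mu\in\Lambda$ and $1\le l\le\infty$. Suppose that
\begin{equation}\label{nonres}
2k+1+\mu i\ne0\quad\text{for all integers } 0\le i\le k\le l .
\end{equation}
Then there is a form $\Omega_{\mu,l}$ of type $10$, with a fold and trace $\delta_\mu$, such that:

a) For $l$ finite, $\Omega_{\mu,l}$ is polynomial and $\Omega_{\mu,l}\wedge d\Omega_{\mu,l}\equiv0 \bmod s^l$. For $l=\infty$ it is integrable.

b) Modulo $s^2$, $\Omega_{\mu,l}$ does not depend on $l$, and it is a rational function of $\mu$ without poles on $\Lambda$.
\end{proposition}

\begin{proof}
We look for a form
$$\Omega=u\,dv-uP\,dt-R\,du,\qquad P=\sum_kP_k(t,v)\,s^k,\qquad R=\sum_kR_k(t,v)\,s^k,$$
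where the $P_k$ and $R_k=a_k(v)+t\,b_k(v)$ are polynomials divisible by $v$. Write $[P,R]=P\,\partial_vR-R\,\partial_vP$. The kernel of $\Omega$ is spanned by $D+P\partial_v$ and $\partial_s+(R/u)\partial_v$. Their bracket is $-(E/u)\,\partial_v$, where
$$E=u\,\partial_sP-DR-[P,R].$$
Hence $\Omega\wedge d\Omega=\pm\,uE\;dt\wedge dv\wedge ds$. Put
$$F_k=tP_k+2R_k,\qquad G_k=b_k-kP_k+\sum_{i+j=k}[P_i,R_j].$$
The coefficient of $s^k$ in $E$ is $(k+1)\,tF_{k+1}-G_k$.

Give the monomial $t^jv^{i+1}$ the weight $j-2i$, and let $\operatorname{wt}$ denote the least weight occurring in a polynomial. The bracket adds weights. We start from $F_0=f_\mu$ and construct the other terms recursively, so that
\begin{equation}\label{weights}
\operatorname{wt}F_k,\ \operatorname{wt}R_k\ge-2k,\qquad \operatorname{wt}P_k\ge-2k-1,\qquad \deg_tF_k\le4,\qquad \deg_tP_k\le3 .
\end{equation}
These conditions hold for $F_0$. Suppose that $F_k$ is known, as well as $P_j,R_j$ for $j<k$. Set
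$$a_k=\tfrac12F_k(0,v),\qquad P_k=(F_k-2a_k)/t-2b_k,$$
with $b_k$ still to be chosen. Since $a_0=\mu v/2$, we get
$$G_k(0,v)=(2k+1)\,b_k+\mu\,(v\,b_k'-b_k)+Q_k(v),$$
where $Q_k$ is already known, is divisible by $v$, and has $\operatorname{wt}Q_k\ge-2k-1$. So $Q_k$ is a combination of the $v^{i+1}$ with $0\le i\le k$. The operator acting on $b_k$ multiplies $v^{i+1}$ by $2k+1+\mu i$. By \eqref{nonres} there is a unique combination $b_k$ of these monomials for which $G_k(0,v)=0$. We then define
$$F_{k+1}=G_k/\bigl((k+1)\,t\bigr).$$
The bounds \eqref{weights} hold for $P_k$ and $R_k$. Moreover $\operatorname{wt}G_k\ge-2k-1$ and $\deg_tG_k\le4$, so they hold for $F_{k+1}$.

Let $\Omega_{\mu,l}$ be the form obtained from the $P_k,R_k$ with $k\le l$. Assertion a) holds by construction. Assertion b) holds because the only divisors for $k\le1$ are $1$, $3$ and $3+\mu$.

Finally, the coefficients of $dt,dv,ds$ are
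$$A=-sP-t\,(tP+2R),\qquad B=u,\qquad C=-R .$$
By \eqref{weights}, the total degrees of $F_k$, $P_k$, $R_k$ are at most $k+7$, $k+6$, $k+2$ respectively. So the form is of type $10$. On $s=0$ we have $A=-tf_\mu$, $B=t^2$ and $C=-\mu v/2+O(t)$. This gives the fold and the trace.
\end{proof}

\begin{proposition}\label{resonant}
If $\mu\in\Lambda_0$, then $\delta_\mu$ has no reflection.
\end{proposition}

\begin{proof}
Write $\mu=-J/I$ and $\delta=\delta_\mu$. The function $\xi=t^2v$ satisfies
$$\delta\xi=(\mu+2+t)\,\xi(1-\xi)+\varepsilon\xi^3 .$$
Put $V=e^{-t}v/(1-\xi)$. Then $V\equiv v \bmod t$, so $K((t))=K_0(V)((t))$. We compute $\delta V/V=\mu+\varepsilon\xi^2/(1-\xi)$, and $\xi/(1-\xi)=t^2e^tV$. Hence, in the coordinates $(t,V)$,
$$\delta=t\,\partial_t+(\mu+\varepsilon h)\,V\partial_V,\qquad h=\sum_{i\ge2}(-t^2e^tV)^i\ \in\ t\,\Q[V][[t]].$$

The operator $t\partial_t+\mu V\partial_V$ multiplies $t^mV^i$ by $m+\mu i$. For $-J\le m\le0$ and $i\in\mathbb Z$, this number vanishes only at $(m,i)=(-J,-I)$ and $(0,0)$. We can therefore choose successively Laurent polynomials $T_m\in\varepsilon\,\Q[\varepsilon][V,V^{-1}]$, for $-J<m\le0$, so that
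$$T=t^{-J}V^{-I}+\sum_{-J<m\le0}T_m(V)\,t^m\qquad\text{satisfies}\qquad \delta T=\lambda+O(t).$$
Here $\lambda\in\Q[\varepsilon]$ is the coefficient of $t^0V^0$ in $\varepsilon h\,V\partial_VT$. The coefficient of $\varepsilon$ in $\lambda$ is $-I$ times the coefficient of $t^JV^I$ in $h$. As $I\ge2$ and $J\ge4I$, the latter equals
$$(-1)^I\,I^{J-2I}/(J-2I)!\ \ne0 .$$
Since $\varepsilon$ is transcendental, $\lambda\ne0$.

Suppose that $\iota$ is a reflection. Applying \eqref{commute} to $v$ gives $f_\mu=\iota(\rho f_\mu)$, so $\rho\equiv1 \bmod t$. Applying it to $T$ then gives $\delta(\iota T)=\lambda+O(t)$. Thus $U=T+\iota T$ satisfies
$$\delta U=2\lambda+O(t).$$
Because $J$ is odd, the terms in $t^{-J}$ cancel in $U$. So the leading term of $U$ is $U_m(V)\,t^m$, with $-J<m\le0$ and $0\ne U_m\in K_0(V)$.

If $m<0$, then $mU_m+\mu VU_m'=0$. So $U_m'/U_m$ has residue $mI/J$ at $V=0$, which is not an integer. If $m=0$, then $U_0'=2\lambda/(\mu V)$ has a non-zero residue. Both are impossible for a rational function.
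\end{proof}

\section{Jets of integrable forms and main Theorem.}\label{end}

\begin{theorem}\label{main}
Consider integrable $q$-forms in $n$ variables, with $1\le q\le n-2$.

a) There is a formal integrable form with rational coefficients whose $(2q+4)$-jet is not the jet of any convergent integrable form. For $q=1$ the form \eqref{explicit} is an example.

b) There is a convergent integrable form whose $(2q+6)$-jet is not the jet of any integrable form with coefficients in $\cN$.

c) For every sequence $M$ of positive numbers, there is a formal integrable form whose $(2q+8)$-jet is not the jet of any integrable form with coefficients in $\cO(M)$.

d) For every $l$ there is a polynomial form satisfying \eqref{frob} modulo $\m^l$ whose $(2q+8)$-jet is not the jet of any formal integrable form. Furthermore, the set $\Jet^{2q+8}(\hO)$ is not constructible.
\end{theorem}

\subsection{End of the proof: convergent and algebraic forms.}

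Let $\omega_{\kappa,c}$ be the blow-down of $\Omega_{\kappa,c}$, taken with $N=6$ if $\kappa=0$ and with $N=8$ otherwise. It is integrable, by Propositions \ref{blowdown} and \ref{linfamily}. Lemma \ref{conv} and Propositions \ref{key}, \ref{linfamily} and \ref{stokes} show that
\begin{equation}\label{criterion}
j^\nu\omega_{\kappa,c}\in\Jet^\nu(\cO)\iff c=-\Phi(\kappa)\iff \omega_{\kappa,c}\ \text{converges}.
\end{equation}
Since $\Phi(0)=0$, the form $\omega_{0,1}$ proves a); see Remark \ref{example}.

For b), observe that $\Phi$ is entire and not a polynomial, hence not an algebraic function. So, for each non-zero polynomial $Q$ in two variables over $\Q$, the function $Q(\kappa,\Phi(\kappa))$ has at most countably many zeros. We may then choose $\kappa$ such that $\kappa$ and $c=-\Phi(\kappa)$ are algebraically independent over $\Q$. The form $\omega_{\kappa,c}$ converges.

Let $\alpha$ be a field automorphism of $\C$ with $\alpha(\kappa)=\kappa$ and $\alpha(c)=c+1$. Acting on Taylor coefficients, $\alpha$ preserves $\cN$ and the equations \eqref{frob}. By Proposition \ref{linfamily} c), it sends $\omega_{\kappa,c}$ to $\omega_{\kappa,c+1}$. If $j^\nu\omega_{\kappa,c}$ belonged to $\Jet^\nu(\cN)$, we would obtain
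$$j^\nu\omega_{\kappa,c+1}\in\Jet^\nu(\cN)\subset\Jet^\nu(\cO),$$
contradicting \eqref{criterion}. This proves b).

\subsection{End of the proof: growth and approximate solutions.}

Now let $\nu=2q+8$. Condition \eqref{nonres} holds with $l=1$ for every $\mu\in\Lambda$. Denote by $j(\mu)$ the $\nu$-jet of the blow-down of $\Omega_{\mu,1}$. By Propositions \ref{blowdown} b) and \ref{nonlin} b), $j$ is a rational map without poles on $\Lambda$, and $j(\mu)$ is also the $\nu$-jet of the blow-down of $\Omega_{\mu,l}$ whenever that form is defined.

For irrational $\mu$ we can take $l=\infty$. For $\mu\in\Lambda_0$ we apply Propositions \ref{key} a) and \ref{resonant}. We conclude that
\begin{equation}\label{dichotomy}
j(\mu)\in\Jet^\nu(\hO)\ \text{ for }\mu\in\Lambda-\Q,\qquad
j(\mu)\notin\Jet^\nu(\hO)\ \text{ for }\mu\in\Lambda_0 .
\end{equation}

Part c) follows by a category argument, of the kind used for small divisors since Cremer \cite{Cr}. For a positive integer $L$, consider the integrable forms whose coefficients satisfy \eqref{bound}. They make up a compact set for the topology of coefficientwise convergence, since each Taylor coefficient of \eqref{frob} involves finitely many unknowns. Hence the set $\Lambda_L$ of those $\mu\in\Lambda$ for which $j(\mu)$ is the jet of such a form is closed. By \eqref{dichotomy} it misses the dense set $\Lambda_0$, so it is nowhere dense. By Baire's theorem there is an irrational $\mu\in\Lambda$ outside $\bigcup_{L\ge1}\Lambda_L$. The blow-down of $\Omega_{\mu,\infty}$ has the required property.

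For d) we use resonances of high order, as is done for other differential equations in \cite{DL}. Given $l\ge1$, choose $\mu=-J/I\in\Lambda_0$ with $J>2l+1$. A relation $2k+1+\mu i=0$ forces $J$ to divide $2k+1$, so \eqref{nonres} holds. The blow-down of $\Omega_{\mu,l}$ is polynomial, and it satisfies \eqref{frob} modulo $\m^l$ by Proposition \ref{blowdown} a). Its $\nu$-jet is $j(\mu)$, which is not in $\Jet^\nu(\hO)$.

Lastly, if $\Jet^\nu(\hO)$ were constructible, its inverse image under $j$ would be a finite or cofinite subset of $\C$. This is excluded by \eqref{dichotomy}, and Theorem \ref{main} is proved. \qed

\begin{remark}
Parts a) and b) are statements about foliations, and do not depend on the defining form or the coordinates. Indeed, suppose $\omega=h\,\phi^*\omega'$, where $h\in\hO$, $\phi$ is a formal change of coordinates and $\omega'$ is integrable. Truncating $h$ and $\phi$ shows that if $j^k\omega'$ lies in $\Jet^k(\cO)$ or $\Jet^k(\cN)$, then so does $j^k\omega$. In particular, the examples may be divided by the greatest common divisor of their coefficients. Also, no integrable form with the jet of part b) defines a foliation formally equivalent to an algebraic one.
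\end{remark}

\begin{remark}
In three variables, the formula $\{h_1,h_2\}\,dx\wedge dy\wedge dz=dh_1\wedge dh_2\wedge\omega$ identifies integrable one-forms with Poisson structures. So all four parts of Theorem \ref{main} hold for Poisson structures on $(\C^3,0)$, with jets of orders $6$, $8$, $10$ and $10$.
\end{remark}

\end{document}
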